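\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hcentering,vcentering,total={5.9in,8.2in}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\S{\mathbb{S}}
\def\T{\mathbb{T}}
\def\CP{\mathbb{CP}}
\def\D{\mathcal{D}}
\def\cC{\mathcal{C}}
\def\cW{\mathcal{W}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cM{\mathcal{M}}
\def\d{\mathrm{d}}
\def\std{\mathrm{std}}
\def\can{\mathrm{can}}
\def\id{\mathrm{id}}
\def\ev{\mathrm{ev}}
\def\Fat{\mathrm{Fat}}
\def\half{\tfrac12}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The $h$-principle fails for fat distributions of every rank and corank}
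\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $h$-principle fails for fat distributions on closed manifolds, in every corank $k\geq2$ and every positive rank in which they exist. This answers a question of Fern\'andez, del Pino and Zhou, and proves the conjecture of Mart\'inez-Aguinaga and del Pino on elliptic $(4,6)$ distributions.

First, for each such rank and corank, we exhibit a closed manifold with infinitely many fat distributions that are formally homotopic but pairwise not homotopic. On the same manifold, injectivity fails for every higher homotopy group as well.

Secondly, in corank $2$ and every rank, we find infinitely many formally homotopic fat distributions that remain distinct up to homotopy and diffeomorphism. They are all holomorphic contact structures.

The main new tool is a surgery along horizontal circles, available in all ranks and coranks. It produces fat manifolds whose contactisations bound subcritical Weinstein domains.
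\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

On an open manifold, any class of distributions defined by an open and diffeomorphism-invariant condition satisfies the $h$-principle \cite{Gr}. On closed manifolds each class must be treated separately. The $h$-principle fails for contact structures \cite{Be}, although it holds for the overtwisted ones \cite{BEM}. It holds for even-contact structures \cite{Mc87}, and for $(3,5)$, $(3,6)$ and hyperbolic $(4,6)$ distributions \cite{MP}. See \cite{JZ} for recent flexibility results in corank $2$ and odd rank.

The main candidates for rigidity in higher corank are the \emph{fat} distributions \cite{We80,Mo}. Mart\'inez-Aguinaga and del Pino \cite{MP} conjectured that the $h$-principle fails in the first case, that of elliptic distributions of rank $4$ in dimension $6$. Fern\'andez, del Pino and Zhou \cite{FPZ} proposed to study a fat manifold through the contact topology of its \emph{contactisation}. In this way they proved rigidity for a class of submanifolds in corank $2$, the prelegendrians. They asked whether the $h$-principle fails for the distributions themselves in corank $k>1$ \cite[\S1.4]{FPZ}.

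We show that it fails in every rank and corank. We know of no earlier class of maximally non-integrable distributions, other than contact structures, for which the $h$-principle has been shown to fail.

\subsection{Fat manifolds and formal fat distributions}

Call a skew-symmetric bilinear map $\Omega:V\times V\to Q$ \emph{fat} if $p\circ\Omega$ is non-degenerate for every non-zero $p\in Q^*$.

\begin{definition}
A distribution $\D\subseteq TM$ is \emph{fat} if its curvature $\Omega_\D(X,Y)=-[X,Y]\bmod\D$ is fat at each point. A \emph{formal fat distribution} is a distribution $\D$ together with any field of fat maps $\D\times\D\to TM/\D$.
\end{definition}

The \emph{type} of $\D$ is the pair $(r,k)$ formed by its rank and corank. A type is \emph{admissible} if $r>0$ and a germ of fat distribution of that type exists. Every corank occurs, with infinitely many ranks \cite[\S2.1]{FPZ}. For a fixed type, $\D\mapsto(\D,\Omega_\D)$ defines a map
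\[
\Fat(M)\longrightarrow\Fat^f(M)
\]
from the space of fat distributions to the space of formal ones. The $h$-principle is the assertion that this map is a weak homotopy equivalence.

The \emph{contactisation} $\cC(M,\D)$ is the sphere bundle of the annihilator $\D^\perp\subseteq T^*M$, with its tautological co-oriented hyperplane field. It is a contact manifold exactly when $\D$ is fat \cite[\S2.2]{FPZ}.

\subsection{Main results}

\subsubsection{Rigidity in every type}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(r,k)$ be admissible, with $k\geq2$, and put $N=r+k$. The closed manifold
\[
M=\#_4(\S^1\times\S^{N-1})\;\#\;\#_3(\S^2\times\S^{N-2})
\]
carries a fat distribution $\D$ of type $(r,k)$ with the following properties.
\begin{enumerate}
\item There are infinitely many fat distributions on $M$ that are formally homotopic to $\D$ and pairwise not homotopic through fat distributions.
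\item For every $j\geq1$, the kernel of $\pi_j(\Fat(M),\D)\to\pi_j(\Fat^f(M),\D)$ contains an element of infinite order.
\end{enumerate}
\end{theorem}

The case $(r,k)=(4,2)$ is the conjecture of \cite{MP}. The case $(4,3)$ shows that the $h$-principle fails for quaternionic contact structures in dimension $7$ \cite{Bi}.

The proof has three steps. We first construct $\D$ so that $\cC(M,\D)$ bounds a subcritical Weinstein domain $W$. Next, holomorphic spheres show that contactomorphisms cannot move certain spheres that bound discs in $W$ to spheres of infinite order in $\pi_*(W)$. Finally, we construct diffeomorphisms of $M$ that do move such a sphere in this way, while preserving the formal class of $\D$. The exotic distributions are pullbacks of $\D$ by these diffeomorphisms.

\subsubsection{Round surgery}

The first step requires a way of cutting and pasting fat manifolds. There is no Darboux theorem for them, and in some types, such as $(4,3)$, there are no horizontal surfaces. Horizontal circles do exist in every type, and we show that a round $1$-handle can be attached along suitable pairs of them (Theorem \ref{thm:surgery}). Using null-homotopic circles creates the $2$-spheres that the last step needs. On the contactisation, the operation is a handle attachment in the spirit of \cite{We91,Ada,Av}. What is new is that the resulting contact manifold is again a contactisation.

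\subsubsection{Rigidity up to diffeomorphism}

The examples in Theorem \ref{thm:main} are all diffeomorphic to one another. In corank $2$ rigidity persists modulo diffeomorphisms.

\begin{theorem}\label{thm:torsion}
For every $n\geq1$ there is a closed $(4n+2)$-manifold with fat distributions $\D_1,\D_2,\dots$ of corank $2$ such that:
\begin{enumerate}
\item each $\D_m$ is a holomorphic contact structure, for a complex structure depending on $m$;
\item the $\D_m$ are all formally homotopic;
\item their contactisations are pairwise not contactomorphic.
\end{enumerate}
In particular, if $m\neq m'$, no diffeomorphism takes $\D_m$ to a fat distribution homotopic to $\D_{m'}$.
\end{theorem}

This family is a complex analogue of the tight contact structures on $\T^3$ \cite{Gi,Kan} and of their generalisation in \cite{MNW}.

\subsection{Open questions}

Our results concern injectivity. They do not decide the existence problem, nor whether an overtwisted class exists, as asked in \cite{FPZ}.

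\begin{question}
Is every formal fat distribution on a closed manifold homotopic to a fat one?
\end{question}

\begin{question}
In every corank $k\geq3$, is there a formal class containing infinitely many fat distributions up to homotopy and diffeomorphism?
\end{question}

\subsection{Outline of the article}

Section \ref{sec:fat} fixes the local model and explains how Gray stability is used. Section \ref{sec:surgery} constructs $(M,\D)$. Section \ref{sec:spheres} proves the constraint on contactomorphisms. In Section \ref{sec:exotic} we build the diffeomorphisms and prove Theorem \ref{thm:main}. Theorem \ref{thm:torsion} is proved in Section \ref{sec:torsion}, which is independent of Sections \ref{sec:surgery}--\ref{sec:exotic}.

\section{Fat manifolds}\label{sec:fat}

In this section we collect the basic facts that we need. Contactomorphisms are assumed to preserve co-orientations.

\subsection{Fat forms}

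An $\R^k$-valued $1$-form $\alpha$ on $M$ is a \emph{fat form} if $\ip{p,\alpha}$ is a contact form on $M\times\S^{k-1}$. Here and below, $p$ denotes the point of $\S^{k-1}\subseteq\R^k$. A contact form has no zeros, so the components of a fat form are pointwise independent. Hence $(x,p)\mapsto\ip{p,\alpha_x}$ identifies $M\times\S^{k-1}$ with the sphere bundle of the annihilator of $\D=\ker\alpha$. Therefore $\D$ is fat, its curvature is $\d\alpha|_\D$, and
\[
\cC(M,\D)=(M\times\S^{k-1},\ker\ip{p,\alpha}).
\]

\subsection{The standard model}

Fix an admissible type $(r,k)$ with $k\geq2$, and put $V=\R^r$ and $N=r+k$. Admissibility implies that $\S^{r-1}$ has $k$ independent vector fields \cite[\S2.1]{FPZ}. By the theorems of Adams \cite{Ad} and Hurwitz--Radon, there is a linear family $(J_p)_{p\in\R^k}$ of skew-symmetric endomorphisms of $V$ with $J_p^2=-|p|^2$. In particular $r\geq4$ and $N\geq6$. Define $\Omega:V\times V\to\R^k$ by $\ip{p,\Omega(v,v')}=\ip{J_pv,v'}$. Then
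\[
\alpha_\std=\d z+\half\Omega(v,\d v),\qquad (v,z)\in V\times\R^k,
\]
is a fat form with curvature $\Omega$. This is a group of Heisenberg type in the sense of Kaplan \cite{Kap}.

\subsection{Families of diffeomorphisms}

Let $I=[0,1]$. A \emph{$j$-family} of diffeomorphisms is a smooth family $f=(f_\kappa)_{\kappa\in I^j}$ with $f_\kappa=\id$ for $\kappa$ near $\partial I^j$. A $0$-family is thus a single, arbitrary, diffeomorphism. The pullbacks $f_\kappa^*\D$ define a class $[f^*\D]\in\pi_j(\Fat(M),\D)$.

\begin{lemma}\label{lem:gray}
Let $(M,\D)$ be a closed fat manifold with contactisation $\pi:Y\to M$, and let $f$ be a $j$-family with $[f^*\D]$ trivial. Then there is a $j$-family $\varphi$ of contactomorphisms of $Y$ such that $\pi\circ\varphi_\kappa$ and $f_\kappa\circ\pi$ are homotopic as maps $I^j\times Y\to M$, relative to $\partial I^j\times Y$.
\end{lemma}

\begin{proof}
Fatness is open, so there is a smooth family of fat distributions $\D_{\kappa,t}$, $t\in I$, with $\D_{\kappa,1}=f_\kappa^*\D$, and equal to $\D$ when $t=0$ or $\kappa$ is near $\partial I^j$. Gray stability with parameters gives contactomorphisms $\psi_{\kappa,t}:Y\to\cC(M,\D_{\kappa,t})$, equal to the identity for those same parameters. Let $\hat f_\kappa:\cC(M,f_\kappa^*\D)\to Y$ be the natural lift of $f_\kappa$, and set $\varphi_\kappa=\hat f_\kappa\circ\psi_{\kappa,1}$. The homotopy is $f_\kappa\circ\pi\circ\psi_{\kappa,t}$.
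\end{proof}

\section{Round surgery}\label{sec:surgery}

In this section we construct the fat manifold of Theorem \ref{thm:main}. Formal fat distributions make sense in any vector bundle of rank $N$. We call such a structure \emph{trivial} if it is homotopic to one that is constant in some framing of the bundle.

\begin{theorem}\label{thm:surgery}
Let $\cW=\natural_4(\S^1\times B^N)\,\natural\,\natural_3(\S^2\times B^{N-1})$ and $M=\partial\cW$. There is a fat form $\alpha$ on $M$, of type $(r,k)$, with the following properties.
\begin{enumerate}
\item The contactisation $M\times\S^{k-1}$ bounds a Weinstein domain $W$ whose critical points have index at most $k+1$. It is homeomorphic to $\cW\times\S^{k-1}$ relative to the boundary.
\item The formal fat distribution of $\ker\alpha$ becomes trivial when pulled back by any map from a finite $2$-complex to $M$.
\end{enumerate}
\end{theorem}

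Since $\dim W=r+2k\geq2(k+2)$, the domain $W$ is subcritical.

\subsection{Auxiliary lemmas on Liouville forms}

\begin{lemma}\label{lem:linear}
Let $K$ be a manifold with a map $p:K\to\S^{k-1}$.
\begin{enumerate}
\item Let $E\subseteq K\times V$ be a $J_p$-invariant subbundle. On $T^*K\oplus E$, with fibre coordinates $(\xi,u)$, the form $\lambda_\can+\half\ip{J_pu,\d u}$ is a Liouville form. Its Liouville vector field is $\xi\partial_\xi+\half u\partial_u$.
\item Let $H\to K$ be a vector bundle with fibrewise linear maps $\xi:H\to T^*K$ and $y:H\to V$. Suppose that $\mu=\xi^*\lambda_\can+\half\ip{J_py,\d y}$ is a Liouville form near the zero section $K$. For a vector field $\nu$ on $K$ put $G_\nu=-\xi(\nu)$. Then the Liouville vector field of $\mu+\d G_\nu$ is equal to $\nu$ along $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The second summand does not involve $\xi$. Hence only its restriction to the fibres of $E$ contributes to the top power of the differential, and there its differential is the symplectic form $\ip{J_p\cdot,\cdot}$. The $1$-form annihilates the given vector field and is homogeneous of degree one under its flow. Cartan's formula concludes.

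(2) At points of $K$ we have $\mu=0$ and $\iota_\nu\d\mu=\d G_\nu$.
\end{proof}

\begin{lemma}\label{lem:lyapunov}
Let $H\to K$ be a Euclidean disc bundle over a compact Riemannian manifold, possibly with boundary, with fibre norm $\rho$. Let $Z$ be a vector field on $H$ with $Z(\rho^2)\geq\rho^2/2$, equal along $K$ to the gradient of a Morse function $m$. For large $C$, the field $Z$ is gradient-like for the Morse function $\phi=m+C\rho^2$, whose critical points have index at most $\dim K$.
\end{lemma}

\begin{proof}
There is a constant $C_1$ with $Z(m)\geq|\nabla m|^2-C_1\rho|\nabla m|$. Hence $Z(\phi)\geq\half|\nabla m|^2+\half(C-C_1^2)\rho^2$. Both $|Z|$ and $|\d\phi|$ are bounded by a multiple of $|\nabla m|+\rho$. The critical points of $\phi$ and their indices are those of $m$.
\end{proof}

We will also use the following standard remark. Suppose the contact structure on the boundary of a Weinstein domain is homotopic, through contact structures, to $\ker\beta$. Then we may arrange that the Liouville form restricts to $\beta$, without changing the indices. To do so, apply Gray stability, rescale, and attach a piece of the symplectisation.

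\subsection{The Hopf manifold}\label{subsec:hopf}

Let $B^N\subseteq V\times\R^k$ be the unit ball, with norm $\rho$. On $\cW_0=(\R/t_0\Z)\times B^N$ consider
\[
\alpha_0=\d z+z\,\d t+\half\Omega(v,\d v).
\]
The diffeomorphism
\begin{equation}\label{eq:hopf}
\R\times\S^{N-1}\to(V\times\R^k)\setminus\{0\},\qquad(t,v,z)\mapsto(e^{t/2}v,e^tz),
\end{equation}
pulls $\alpha_\std$ back to $e^t\alpha_0$. Thus $\alpha_0$ is a fat form on $M_0=\partial\cW_0$. Any compact ball in $(V\times\R^k)\setminus\{0\}$ embeds in $M_0$ as a fat manifold once $t_0$ is large.

Given $p\in\S^{k-1}$, we always write $z=ap+z^\perp$, with $a=\ip{p,z}$. On $W_0=\cW_0\times\S^{k-1}$ we have
\[
\ip{p,\alpha_0}=\d a+\big(a\,\d t-\ip{z^\perp,\d p}\big)+\half\ip{J_pv,\d v}.
\]
The bracket is the canonical form of $T^*K_0$, where $K_0=(\R/t_0\Z)\times\S^{k-1}$. In the notation of Lemma \ref{lem:linear}, the right-hand side is therefore $\mu+\d G_\nu$ with $\nu=-\partial_t$. It is a Liouville form, with vector field $z\partial_z+\half v\partial_v-\partial_t$.

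Move $\nu$ linearly to $0$, and then to the gradient of a small multiple of a Morse function on $K_0$. During the first stage the Liouville vector field $Z$ satisfies $Z(\rho^2)\geq\rho^2$. During the second it changes by a $C^1$-small vector field tangent to $K_0$, so $Z(\rho^2)\geq\rho^2/2$. In particular it stays transverse to the boundary. By Lemma \ref{lem:lyapunov}, \emph{$W_0$ is a Weinstein filling of $\cC(M_0,\ker\alpha_0)$ with indices at most $k$.}

\subsection{Horizontal circles}

Choose unit vectors $v_0\in V$ and $p_0\in\R^k$. In the plane spanned by $v_0$ and $J_{p_0}v_0$, let $c_1:\R/\ell\Z\to V$ be a unit speed figure eight whose two lobes have opposite signed areas. On this plane $\Omega$ is the area form times $p_0$. Hence there is $h_1:\R/\ell\Z\to\R^k$ with $\d h_1=-\half\Omega(c_1,\d c_1)$, and the curves $(\pm c_1,h_1)$ are embedded and tangent to $\ker\alpha_\std$.

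Given a large $L>0$, define on $\R/L\ell\Z$
\[
c(x)=Lc_1(x/L),\qquad h(x)=L^2h_1(x/L),\qquad e(x)=c'(x).
\]
The vector $e$ has unit length, and all its derivatives are $O(1/L)$. Consider the tube
\[
U=\{(x,y,z)\in(\R/L\ell\Z)\times V\times\R^k:\ y\perp e(x),\ \rho^2:=|y|^2+|z|^2\leq1\}
\]
and the maps
\[
\Psi_\pm:U\to V\times\R^k,\qquad\Psi_\pm(x,y,z)=\big(\pm c(x)+y,\ h(x)+z\mp\half\Omega(c(x),y)\big).
\]
They are embeddings for large $L$. Indeed, after the dilation $(v,z)\mapsto(v/L,z/L^2)$ they parametrise arbitrarily thin tubular neighbourhoods of the fixed curves $(\pm c_1,h_1)$. Expanding, and using $\d h=-\half\Omega(c,\d c)$, we obtain
\begin{equation}\label{eq:tube}
\Psi_\pm^*\alpha_\std=\d z\pm\Omega(y,e)\,\d x+\half\Omega(y,\d y).
\end{equation}

\subsection{The handle}

Let $X=[-L,L]\times\R/L\ell\Z$, with coordinates $(s,x)$ and the flat metric. Fix a smooth function $\psi_1$ on $[-1,1]$, equal to $\pi$ on $[-1,-\half]$ and to $0$ on $[\half,1]$. Put $\psi(s)=\psi_1(s/L)$ and
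\[
\theta_0=\cos\psi\,\d s+\sin\psi\,\d x,\qquad\theta_1=-\sin\psi\,\d s+\cos\psi\,\d x.
\]
Let $e_0,e_1$ be the dual frame. Where $\pm s\geq L/2$ we have $\theta_0=\d|s|$ and $\theta_1=\pm\d x$. On $\cH=[-L,L]\times U$ define
\[
\alpha_\cH=\d z+z\,\theta_0+\Omega(y,e)\,\theta_1+\half\Omega(y,\d y).
\]
Its restriction to $\{s=\pm L\}$ is the form \eqref{eq:tube}. The product $H=\cH\times\S^{k-1}$ is a disc bundle over $K=X\times\S^{k-1}$, with fibre norm $\rho$.

\begin{proposition}\label{prop:handle}
For large $L$ there is a function $G$ on $H$, vanishing near $\{|s|=L\}$, such that $\lambda_\tau=\ip{p,\alpha_\cH}+\tau\,\d G$ is a Liouville form for all $\tau\in[0,1]$. Its Liouville vector field $Z_\tau$ satisfies:
\begin{enumerate}
\item $Z_\tau(\rho^2)\geq\rho^2/2$;
\item $Z_\tau(|s|)<0$ where $|s|\geq L/2$;
\item along $K$, the field $Z_1$ is the gradient of a Morse function on $K$.
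\end{enumerate}
\end{proposition}

\begin{proof}
Put $b=\ip{J_py,e}$ and $\xi=a\theta_0+b\theta_1-\ip{z^\perp,\d p}$, which we regard as a map $H\to T^*K$. Then
\begin{equation}\label{eq:lambda}
\ip{p,\alpha_\cH}=\d a+\xi^*\lambda_\can+\half\ip{J_py,\d y},\qquad a=G_{-e_0}.
\end{equation}

\emph{Step 1: constant coefficients.} Consider first the same formula with $\psi$ and $e$ constant. Write $y=u-bJ_pe$, where $u$ lies in the $J_p$-invariant space $E_p=\{e,J_pe\}^\perp$. Then $\rho^2=a^2+b^2+|z^\perp|^2+|u|^2$. Define $T\in\R^k$ by $\ip{T,p'}=\ip{J_pu,J_{p'}e}$ for all $p'\in\R^k$. The vector $T$ is linear in $u$, orthogonal to $p$, and satisfies $|T|\leq|u|$. We have
\[
\ip{J_py,\d y}=\ip{J_pu+be,\ \d u-\d b\,J_pe-bJ_{\d p}e}=\ip{J_pu,\d u}-b\ip{T,\d p}.
\]
In terms of the new coordinate $\zeta=z^\perp+\half bT$, the form \eqref{eq:lambda} becomes
\[
\d a+\big(a\theta_0+b\theta_1-\ip{\zeta,\d p}\big)+\half\ip{J_pu,\d u}.
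\]
By Lemma \ref{lem:linear}(1) this is a Liouville form. The contractions of its differential with $e_0$ and $e_1$ are $-\d a$ and $-\d b$. Its Liouville vector field is therefore
\[
Z=-e_0+a\partial_a+b\partial_b+\zeta\partial_\zeta+\half u\partial_u.
\]
Thus $Z(z^\perp)=z^\perp-\frac14bT$. Since $|T|\leq1$,
\[
Z(\rho^2)=2a^2+2b^2+2|z^\perp|^2+|u|^2-\half b\ip{z^\perp,T}\geq\rho^2.
\]
If $\nu$ is a constant vector field on $X$, adding $\d G_\nu$ to the form adds $\nu$ to $Z$. This does not affect the inequality.

\emph{Step 2: the function $G$.} Fix a Morse function $m_1$ on $[-1,1]\times\R/\ell\Z$ equal to $-|s|$ for $|s|\geq\half$. Fix also a Morse function $m_2$ on $\S^{k-1}$, and a cut-off function $\chi$ equal to $1$ on $[-\half,\half]$ and to $0$ near $\pm1$. For large $L$,
\[
m(s,x,p)=L\,m_1(s/L,x/L)+L^{-1}\chi(s/L)\,m_2(p)
\]
is a Morse function on $K$. Put $\nu=\nabla m+e_0$ and $G=G_\nu$. The vector field $\nu$ vanishes near $|s|=L$ and is bounded independently of $L$. Its derivatives and its $\S^{k-1}$-component are $O(1/L)$, and $\nu$ itself is $O(1/L)$ where $|s|\geq L/2$.

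\emph{Step 3: comparison.} Work over a unit square containing a point $(s_0,x_0)\in X$. Identify $e(x)^\perp$ with $e(x_0)^\perp$ by rotations that equal the identity at $x_0$ and have derivatives $O(1/L)$. This preserves $\rho$. Then $\lambda_\tau$ is within $O(1/L)$, in $C^3$, of one of the forms of Step 1, and those range over a compact family. So, uniformly in $(s_0,x_0)$ and $\tau$, the form $\lambda_\tau$ is Liouville for large $L$, and $Z_\tau$ is within $O(1/L)$ of the model vector field in $C^1$. This gives (2).

By \eqref{eq:lambda} and Lemma \ref{lem:linear}(2), we have $Z_\tau=-e_0+\tau\nu$ along $K$, which gives (3). Finally, $Z_\tau$ and the model vector field are both tangent to $K$, so the fibre component of their difference is $O(\rho/L)$. Their derivatives of $\rho^2$ thus differ by $O(\rho^2/L)$, which gives (1).
\end{proof}

\subsection{Proof of Theorem \ref{thm:surgery}}

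Fix a large $L$. Take three copies of the pair $\Psi_\pm$ and translate them in the $z$-direction, so that the six images are disjoint and lie in a ball avoiding the origin. Embed this ball in $M_0$, choosing $t_0$ large. On $M_0$ use the fat form $\varrho\alpha_0$, where the function $\varrho>0$ is chosen so that $\varrho\alpha_0=\alpha_\std$ on the ball.

Choose an even function $R:[-L,L]\to[\half,\frac34]$, non-decreasing in $|s|$, with $R=\half$ for $|s|\leq L/2$ and $R(\pm L)=\frac34$. We require that its graph and the segments $\{\pm L\}\times[\frac34,1]$ together form a smooth curve. Put
\[
\cH'=\{\rho\leq R(s)\}\subseteq\cH,\qquad\Sigma=\{\rho=R(s)\}.
\]
Let $\cW$ be obtained by attaching three copies of $\cH'$ to $\cW_0$, using the maps $\Psi_\pm$ on $\{s=\pm L\}$. Let $M_0^\circ$ be the complement in $M_0$ of the six tubes $\{\rho<\frac34\}$. Then $M=\partial\cW$ is the union of $M_0^\circ$ and three copies of $\Sigma$. Near the junctions it is modelled on the smooth hypersurface $\Sigma\cup\{|s|=L,\ \rho\geq\frac34\}$ of $\cH$. By \eqref{eq:tube}, the forms $\varrho\alpha_0$ and $\alpha_\cH$ define a smooth $\R^k$-valued $1$-form $\alpha$ on $M$.

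\subsubsection{The filling}
By Subsection \ref{subsec:hopf}, $W_0$ has a Weinstein structure with boundary form $\ip{p,\varrho\alpha_0}$. The forms $\lambda_\tau$ agree with it on $\{|s|=L\}$, where $Z_\tau$ points into $H$. Gluing along the Liouville flows gives a manifold $W$, with underlying space $\cW\times\S^{k-1}$, and a path of Liouville forms on it. By (1) and (2) of Proposition \ref{prop:handle}, $Z_\tau$ points transversely outwards along $\Sigma\times\S^{k-1}$. So we have a path of Liouville domains. For $\tau=0$ the boundary form is $\ip{p,\alpha}$. It is therefore a contact form, and \emph{$\alpha$ is a fat form}.

For $\tau=1$, the Liouville vector field $Z$ is gradient-like on $W_0$. By Lemma \ref{lem:lyapunov} it is gradient-like on each handle, with indices at most $\dim K=k+1$. The functions are patched as follows. Suppose $\phi_-$ and $\phi_+$ increase strictly along $Z$ in a collar transverse to $Z$, and let $\chi$ be a cut-off function that is non-decreasing along $Z$. Then $(1-\chi)\phi_-+\chi(\phi_++C)$ increases strictly along $Z$ for large $C$. Apply this along the attaching regions. Then apply it along $\partial W$, with $\phi_+$ the flow time, to make the function constant on the boundary. This makes $W$ a Weinstein domain. Together with the remark after Lemma \ref{lem:lyapunov}, it proves (1).

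\subsubsection{The formal class}
Let $C\subseteq M$ be the union of $M_0^\circ$ and the three annuli $\{y=0,\ z=R(s)p_0\}\subseteq\Sigma$. Along $C$ define a $V$-valued $1$-form by
\[
\eta=\varrho^{1/2}(\d v+\half v\,\d t)\ \text{ on }M_0^\circ,\qquad\eta=e\,\theta_1+\d y\ \text{ on the annuli}.
\]
At the junctions both expressions give the differential of the $V$-coordinate of the standard model, so $\eta$ is continuous. We claim that $(\eta,\alpha)$ frames $TM|_C$ and that $\d\alpha=\Omega(\eta\,\cdot,\eta\,\cdot)$ on $\ker\alpha$. In other words, the formal fat distribution is constant in this framing.

On $M_0^\circ$ this follows from \eqref{eq:hopf}. On an annulus, the kernel of $(\eta,\alpha_\cH)$ in $T\cH$ is spanned by $z\partial_z-e_0$. This vector is transverse to $\Sigma$, so $(\eta,\alpha)$ is a framing. At $y=0$ we have
\[
\d\alpha_\cH=\d z\wedge\theta_0+z\,\d\theta_0+\Omega(\eta\,\cdot,\eta\,\cdot).
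\]
On $\ker\alpha$ we have $\d z=-z\theta_0$, so the first term vanishes. The second is supported in $\{|s|\leq L/2\}$, where $\Sigma=\{\rho=\half\}$. There $0=\ip{z,\d z}=-|z|^2\theta_0$ on $\ker\alpha$. As $\d\theta_0$ is a multiple of $\theta_0\wedge\theta_1$, the second term also vanishes. The claim follows.

\subsubsection{The topology}
Each $\cH'$ is a round $1$-handle, so it is the union of a $1$-handle and a $2$-handle. Hence $M\to\cW$ is $(N-2)$-connected. By general position $M_0^\circ\to\cW_0$ is $(N-2)$-connected. So is $C\to\cW$, which up to homotopy is obtained by attaching the same annuli to both sides. Since $N\geq6$, any map from a $2$-complex to $M$ can be homotoped into $C$. This proves (2). It also follows that $w_1(\cW)$ and $w_2(\cW)$ vanish, since they vanish on $C$.

The attaching circle of each $2$-handle runs along one horizontal circle, across the $1$-handle, along the other horizontal circle, and back. The horizontal circles lie in a ball, so it is null-homotopic. In dimension $N\geq4$, null-homotopic circles form a trivial link. The vanishing of $w_1$ and $w_2$ determines the framings of the handles. Hence $\cW\cong\natural_4(\S^1\times B^N)\,\natural\,\natural_3(\S^2\times B^{N-1})$. \qed

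\section{Contactomorphisms of subcritical boundaries}\label{sec:spheres}

In this section we prove the contact-topological input for Theorem \ref{thm:main}. We use a parametric version of the moduli space of spheres of Barth, Geiges and Zehmisch \cite[\S2]{BGZ}, which goes back to Eliashberg, Floer and McDuff \cite{Mc91}. For $j=0$ the conclusion is related to the results of Ghiggini, Niederkr\"uger and Wendl on belt spheres \cite{GNW}.

Let $W$ be a connected Weinstein domain with boundary $Y$. Let $\varphi$ be a $j$-family of contactomorphisms of $Y$, and let $\Delta:(B^{q+1},\S^q)\to(W,Y)$ be a map. They define a sphere
\[
\Theta(\varphi,\Delta):\partial(I^j\times B^{q+1})\to W,\qquad
(\kappa,x)\mapsto\begin{cases}\varphi_\kappa(\Delta(x)),&x\in\S^q,\\ \Delta(x),&\kappa\in\partial I^j.\end{cases}
\]

\begin{proposition}\label{prop:constraint}
Suppose that $\dim W=2d\geq8$, that all indices are at most $l<d$, and that $q=2d-l-1$. Then $\Theta(\varphi,\Delta)$ has finite order in $\pi_{q+j}(W)$.
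\end{proposition}

\subsection{A topological lemma}

\begin{lemma}\label{lem:degree}
Let $B$ be a ball of dimension $i\geq2$, let $B'$ be a compact oriented $i$-manifold, and let $\epsilon:(B',\partial B')\to(B,\partial B)$ have degree $\pm1$. Let $\Theta:\partial(B\times B^2)\to W$ be a map. If $\Theta\circ(\epsilon\times\id)$ extends from $\partial(B'\times B^2)$ to $B'\times B^2$, then $\Theta$ has finite order in $\pi_{i+1}(W)$.
\end{lemma}

\begin{proof}
Identify $B^2$ with $I\times I$. The closure of the complement of the face $B\times I\times\{0\}$ in $\partial(B\times B^2)$ is contractible. After a homotopy, which does not affect the hypothesis, $\Theta$ is constant there. It is then adjoint to a map $\Theta^\flat:(B,\partial B)\to(\Omega W,*)$ into the based loop space. The extension is a null-homotopy of $\Theta^\flat\circ\epsilon$ relative to $\partial B'$. Since $\epsilon$ has degree $\pm1$, the Hurewicz image of $\Theta^\flat$ vanishes. The rational Hurewicz map of a loop space is injective \cite[Appendix]{MM}, so $\Theta^\flat$ has finite order.
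\end{proof}

\subsection{Proof of Proposition \ref{prop:constraint}}

\subsubsection{Splitting}
By a theorem of Cieliebak \cite{Ci}, \cite[\S14.4]{CE}, a subcritical Weinstein manifold is deformation equivalent to a product with $\C$. Using Gray stability, we may thus assume that the completion of $W$ is $\widehat W=\widehat F\times\C$. Here $\widehat F=F_0\cup([0,\infty)\times\partial F_0)$ is the completion of a Weinstein domain $F_0$. Write $D_R\subseteq\C$ for the disc of radius $R$. Choose $F_0$ and $R$ so large that $W$ lies in the interior of $F_0\times D_R$, and put $F=F_0\cup([0,1]\times\partial F_0)$.

The complement of the skeleton in $\widehat W$ is the symplectisation $SY$. Each $\varphi_\kappa$ lifts to a diffeomorphism $\hat\varphi_\kappa$ of $SY$ preserving the Liouville form. For $\kappa$ near $\partial I^j$ we let $\hat\varphi_\kappa$ be the identity of all of $\widehat W$.

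For $R'\geq R$, the pairs $(W,Y)$ and $(F\times D_{R'},\partial(F\times D_{R'}))$ both include into $(\widehat W,SY)$ as homotopy equivalences. The domain $F$ is Weinstein of dimension at least $6$, so $\pi_1(\partial F)=\pi_1(F)$. It has the homotopy type of an $l$-complex. By Poincar\'e duality, its universal cover satisfies $H_i(\widetilde F,\partial\widetilde F)=0$ for $i<2d-2-l=q-1$. The relative Hurewicz and K\"unneth theorems then show that
\[
\pi_{q-1}(F,\partial F)\to\pi_{q+1}\big(F\times D_{R'},\partial(F\times D_{R'})\big),\qquad\delta\mapsto\delta\times\id,
\]
is an isomorphism. Choose a smooth $\delta$ corresponding to $\Delta$, and put $B=I^j\times B^{q-1}$. Then $\Theta(\varphi,\Delta)$ is homotopic in $\widehat W$ to
\[
\Theta:\partial(B\times D_{R'})\to\widehat W,\qquad(\kappa,x,w)\mapsto\hat\varphi_\kappa(\delta(x),w).
\]

\subsubsection{The moduli space}
Give $\CP^1=\C\cup\{\infty\}$ an area form that is standard near $D_R$. Let $W_\kappa\subseteq\widehat W$ be the compact domain bounded by $\hat\varphi_\kappa(Y)$. Form the smooth family of symplectic manifolds
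\[
E_\kappa=\big((\widehat F\times\CP^1)\setminus\operatorname{Int}W\big)\cup_{\hat\varphi_\kappa}W_\kappa.
\]
They contain the hypersurfaces $H_w=\widehat F\times\{w\}$ for $R<|w|\leq\infty$. The symplectic form is exact on each $H_w$ and on $E_\kappa\setminus H_\infty$. There is a diffeomorphism $\Phi_\kappa:E_\kappa\setminus H_\infty\to\widehat W$, given by $\hat\varphi_\kappa$ on the first piece and by the inclusion on the second.

Let $O_\kappa\subseteq E_\kappa$ be the open region enclosed by $\partial(F_0\times D_R)$. Fix a compatible almost complex structure $\cJ_F$ on $\widehat F$, of contact type outside $F_0$. Choose compatible almost complex structures $\cJ_\kappa$ on $E_\kappa$. We take them equal to $\cJ_F\oplus i$ outside $O_\kappa$, equal to it everywhere when $\kappa$ is near $\partial I^j$, and otherwise generic as a family.

Let $\cM$ be the space of pairs $(\kappa,u)$, where $u:\CP^1\to E_\kappa$ is $\cJ_\kappa$-holomorphic, is homologous to $\{v\}\times\CP^1$ with $v\notin F_0$, and satisfies $u(w)\in H_w$ for $w\in\{2R,3R,\infty\}$. Call $u$ \emph{standard} if $u(w)=(v,w)$ for some $v$. We note three facts.

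\begin{itemize}
\item If $u$ meets $(\widehat F\setminus F_0)\times\CP^1$, the maximum principle confines it to that region. A sphere in $\cM$ that lies in a region where $\cJ_\kappa$ is the product structure is standard, because $\widehat F$ is exact. Such spheres are regular. All other spheres in $\cM$ meet $O_\kappa$.
\item By exactness, a non-constant holomorphic sphere meets $H_\infty$ and is not contained in it. Its intersection number with $H_\infty$ is then positive. Our class has intersection number $1$, so its spheres are simple and cannot bubble.
\item For the same reason, a sphere in our class meets each $H_w$ exactly once, transversely. The three conditions therefore just fix its parametrisation.
\end{itemize}

By transversality for simple curves and Gromov compactness \cite{MS}, $\cM$ is an oriented manifold of dimension $j+2d-2$, and
\[
\ev:\cM\to I^j\times\widehat F,\qquad(\kappa,u)\mapsto(\kappa,u(\infty)),
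\]
is proper. Put $\cM_F=\ev^{-1}(I^j\times F)$. This space is compact. Over a neighbourhood of $\partial(I^j\times F)$, all spheres are standard and $\ev$ is a diffeomorphism.

\subsubsection{Conclusion}
Near $\infty$, the $\CP^1$-component of $u(w)$ is $cw+O(1)$. The number $c=c(\kappa,u)\in\C^*$ depends continuously on $(\kappa,u)$ and equals $1$ for standard spheres. Define
\[
\Gamma:\cM_F\times D_{R'}\to\widehat W,\qquad\Gamma(\kappa,u,w)=\Phi_\kappa\big(u(w/c)\big).
\]
Take $R'$ large and $|w|=R'$. By compactness of $\cM_F$, the $\widehat F$-component of $u(w/c)$ is uniformly close to $u(\infty)$, and its $\C$-component is at bounded distance from $w$. Short geodesics and straight segments then join $u(w/c)$ to $(u(\infty),w)$ inside $\widehat F\times(\C\setminus D_R)$. These paths are constant for standard spheres. Hence the restriction of $\Gamma$ to $\partial(\cM_F\times D_{R'})$ is homotopic to
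\[
(\kappa,u,w)\mapsto\hat\varphi_\kappa(u(\infty),w).
\]
In particular, this last map extends over $\cM_F\times D_{R'}$.

Perturb $\id\times\delta:B\to I^j\times F$ away from $\partial B$ to make it transverse to $\ev$. This changes $\Theta$ by a homotopy. Let $B'$ be the fibre product of the two maps. It is a compact oriented manifold, and its projection $\epsilon:B'\to B$ is a diffeomorphism over a neighbourhood of $\partial B$. So $\epsilon$ has degree $\pm1$. Pulling the extension back by $B'\to\cM_F$ shows that $\Theta\circ(\epsilon\times\id)$ extends over $B'\times D_{R'}$. Lemma \ref{lem:degree} completes the proof. \qed

\section{Exotic fat distributions}\label{sec:exotic}

In this section we prove Theorem \ref{thm:main}. Let $\cW$, $M$, $W$ and $\D=\ker\alpha$ be as in Theorem \ref{thm:surgery}. Fix $j\geq0$ and put $q=N-2$.

\subsection{Point pushing}

We use a family version of the classical point-pushing diffeomorphisms. Let $P_0\simeq\S^2\vee\S^2$ be the complement in $B^3$ of two disjoint open balls. By Hilton's theorem \cite{Hi}, $\pi_i(P_0)$ has a summand $\pi_i(\S^i)=\Z$ for every $i\geq2$. Choose $\beta\in\pi_{q+j}(P_0)$ of infinite order. Represent it by a smooth map
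\[
\gamma:I\times I^{N-3}\times I^j\to\operatorname{Int}P_0,\qquad(t,w,\kappa)\mapsto\gamma(t,w,\kappa),
\]
equal to a point $o$ near the boundary. Let $B_0$ be a very small open ball centred at $o$, and put $P=P_0\setminus B_0$.

Isotopy extension with parameters gives diffeomorphisms $g_{t,w,\kappa}$ of $P_0$, supported in its interior, such that:
\begin{itemize}
\item $g_{t,w,\kappa}=\id$ if $t=0$, or if $(w,\kappa)$ is near the boundary of $I^{N-3}\times I^j$;
\item near $\overline{B_0}$, the map $g_{t,w,\kappa}$ is the translation by $\gamma(t,w,\kappa)-o$.
\end{itemize}
In particular $g_{1,w,\kappa}$ restricts to a diffeomorphism of $P$, equal to the identity near $\partial P$.

After rounding corners, $P\times I^{N-2}$ is $\natural_3(\S^2\times B^{N-1})$. Choose an embedded arc $\omega$ in $P$ from $\partial B^3$ to $\partial B_0$. We write
\[
\cW=(P\times I^{N-2})\,\natural\,\natural_4(\S^1\times B^N),
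\]
with the sum performed away from the disc $\omega\times I^{N-2}$ and from the face
\[
A=P\times I^{N-3}\times\{0\}\subseteq M.
\]
Define a $j$-family of diffeomorphisms of $M$, supported in the interior of $A$, by
\[
f_\kappa(x,w)=(g_{1,w,\kappa}(x),w).
\]
For $n\geq1$, the power $f^n=(f_\kappa^n)$ arises from the same construction, applied to the $n$-fold concatenation of $\gamma$ in the variable $t$. That concatenation represents $n\beta$. The next two lemmas therefore apply to every $f^n$.

\begin{lemma}\label{lem:formal}
The class $[f^*\D]$ is trivial in $\pi_j(\Fat^f(M),\D)$.
\end{lemma}

\begin{proof}
The domain $A\subseteq\R^N$ is homotopy equivalent to a wedge of $2$-spheres. By Theorem \ref{thm:surgery}(2), the formal fat distribution of $\D$ is trivial over $A$. Since $\pi_2(\mathrm{GL}_N(\R))=0$, every framing of $A$ is homotopic to a constant one. Thus $\D$ is formally homotopic to some $\sigma\in\Fat^f(M)$ that is constant on $A$ in Euclidean coordinates. It suffices to contract the family $f_\kappa^*\sigma$ relative to $\partial I^j$.

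On $A$, this family is obtained by acting on a constant structure with the matrices
\[
\d f_\kappa=\begin{pmatrix}\partial_xg_{1,w,\kappa}&\partial_wg_{1,w,\kappa}\\0&\id\end{pmatrix}.
\]
First scale the upper right block to zero. Then replace the upper left block by $\partial_xg_{t,w,\kappa}$, with $t$ decreasing from $1$ to $0$. The matrices remain invertible. They equal the identity near $\partial A$ and for $\kappa$ near $\partial I^j$, because $B_0$ is moved by translations. This gives the required contraction.
\end{proof}

\begin{lemma}\label{lem:genuine}
The class $[f^*\D]$ is non-trivial in $\pi_j(\Fat(M),\D)$.
\end{lemma}

\begin{proof}
Suppose it is trivial, and let $\varphi$ be the $j$-family of contactomorphisms of $Y=M\times\S^{k-1}$ given by Lemma \ref{lem:gray}. Consider the disc
\[
\Delta=\omega\times I^{N-2}\times\{p_0\}\subseteq\cW\times\S^{k-1}=W.
\]
It has dimension $q+1$ and its boundary lies in $Y$. Proposition \ref{prop:constraint} applies with $2d=N+k$ and $l=k+1$, since $2d-l-1=N-2=q$. Thus $\Theta(\varphi,\Delta)$ has finite order.

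Let $\Pi:W\to P_0$ be the map that projects to $\cW$, collapses the summands $\S^1\times B^N$, and then projects to $P\subseteq P_0$. On $Y$ it factors through $M$. By Lemma \ref{lem:gray}, we may therefore replace $\varphi_\kappa$ by $f_\kappa\times\id$ when computing the homotopy class of $\Pi\circ\Theta(\varphi,\Delta)$. The resulting map
\[
\partial(I^j\times\omega\times I^{N-2})\to P_0
\]
is the projection to $\omega$, except on the face $I^j\times\omega\times I^{N-3}\times\{0\}$. On that face it is the family of arcs $g_{1,w,\kappa}(\omega)$.

The squares $(t,x)\mapsto g_{t,w,\kappa}(x)$, with $x\in\omega$, give a homotopy of this family of arcs, relative to the boundary of the face. It ends at $\omega$ followed by the loop traced by its endpoint on $\partial B_0$. That loop is a small translate of $\gamma(\cdot,w,\kappa)$. Hence $\Pi\circ\Theta(\varphi,\Delta)$ represents $\pm\beta$, which has infinite order. This is a contradiction.
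\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Take $j=0$. By Lemma \ref{lem:formal}, the fat distributions $(f^n)^*\D$, $n\geq0$, are all formally homotopic. A homotopy between $(f^n)^*\D$ and $(f^{n'})^*\D$ with $n>n'$ would give one between $(f^{n-n'})^*\D$ and $\D$. This is excluded by Lemma \ref{lem:genuine}, which proves (1).

For $j\geq1$ we have $[f^n]=n[f]$ in $\pi_j(\mathrm{Diff}(M))$, so $[(f^n)^*\D]=n[f^*\D]$. By Lemma \ref{lem:genuine} the class $[f^*\D]$ has infinite order, and by Lemma \ref{lem:formal} it is formally trivial. This proves (2). \qed

\section{Exotic holomorphic contact structures}\label{sec:torsion}

In this section we prove Theorem \ref{thm:torsion}. For $n=1$ the manifolds below are Nakamura manifolds \cite{Na}, and their holomorphic contact forms are known; see for instance \cite{KPU}. The use of number fields and of cylindrical contact homology follows Massot, Niederkr\"uger and Wendl \cite{MNW}.

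We need the following case of Bourgeois's Morse--Bott computation \cite{Bo}, as used in the proof of \cite[Theorem A]{MNW}. See also \cite{HN} for foundations in the absence of contractible orbits.

\begin{theorem}\label{thm:cch}
Let $(Y,\xi)$ be a closed contact manifold with a Morse--Bott contact form that has no contractible Reeb orbits. For each primitive free homotopy class $\mathfrak a$, the cylindrical contact homology $HC^{\mathfrak a}(Y,\xi;\Z_2)$ is defined and is natural under contactomorphisms. If all orbits in the class $\mathfrak a$ have the same period, it is isomorphic, ignoring gradings, to the $\Z_2$-homology of the space of these unparametrised orbits.
\end{theorem}

\subsection{The construction}

Take a totally real number field of degree $n+1$, with ring of integers $\mathcal O$ and real embeddings $\sigma_0,\dots,\sigma_n$. Then
\[
\Lambda=\{(\sigma_l(x)+i\sigma_l(y))_{l=0}^n:\ x,y\in\mathcal O\}
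\]
is a lattice in $\C^{n+1}$. All coordinates of a non-zero element of $\Lambda$ are non-zero. Let $\mathcal U$ be the group of totally positive units. By Dirichlet's unit theorem, $u\mapsto(\log\sigma_l(u))_l$ identifies it with a lattice in $\mathfrak h=\{s\in\R^{n+1}:\sum s_l=0\}$.

Let $\mathcal U$ act on $(\C^{n+1}/\Lambda)\times\mathfrak h$ by $(z_l,s_l)\mapsto(\sigma_l(u)^{-1}z_l,\ s_l+\log\sigma_l(u))$. Write $\T^n=\{\phi\in(\R/2\pi\Z)^{n+1}:\sum\phi_l=0\}$. We obtain a closed $(4n+2)$-manifold with a sequence of $\C$-valued $1$-forms:
\[
M=\frac{(\C^{n+1}/\Lambda)\times\mathfrak h}{\mathcal U}\times\T^n,\qquad\alpha_m=\sum_{l=0}^ne^{w_l}\,\d z_l,\qquad w_l=s_l+im\phi_l.
\]
Put $\D_m=\ker\alpha_m$.

\subsection{Proof of Theorem \ref{thm:torsion}}

(1) The local coordinates $z_0,\dots,z_n,w_1,\dots,w_n$ define a complex structure on $M$ for which $\alpha_m$ is holomorphic. The map $w\mapsto[e^{w_0}:\dots:e^{w_n}]$ is a local biholomorphism to $\CP^n$. So $\D_m$ is locally the canonical holomorphic contact structure on the space of complex hyperplanes in $\C^{n+1}$. In particular it is fat \cite[\S4]{FPZ}.

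(2) Put $\eta_l=e^{w_l}\d z_l$. Then $\alpha_m=\sum\eta_l$ and $\d\alpha_m=\sum\d w_l\wedge\eta_l$, where $\sum\d w_l=0$. In the coframe $(\eta_0,\dots,\eta_n,\d w_1,\dots,\d w_n)$, the formal fat distribution of $\D_m$ is thus constant and independent of $m$. It remains to see that these coframes are homotopic.

The forms $\d w_l=\d s_l+im\,\d\phi_l$ are homotopic by varying $m$ through positive reals. The $\eta_l$ are obtained from the fixed forms $e^{s_l}\d z_l$ by the map $\operatorname{diag}(e^{im\phi_l}):\T^n\to\mathrm{SU}(n+1)$. This map is a pointwise product of $n$ loops in a simply connected group, so it is null-homotopic.

(3) The contactisation is $Y_m=M\times\S^1$, with contact form
\[
\lambda=\operatorname{Re}(e^{i\theta}\alpha_m)=\sum_l\operatorname{Re}(P_l\,\d z_l),\qquad P_l=e^{s_l+i(\theta+m\phi_l)}.
\]
Since $\sum\operatorname{Re}(\d P_l/P_l)=\sum\d s_l=0$, the Reeb flow fixes $(s,\phi,\theta)$ and is given by
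\[
\dot z_l=\frac1{(n+1)P_l}.
\]
The fundamental group is $\Lambda\rtimes(\mathcal U\times\Z^{n+1})$, with $\Z^{n+1}$ acting trivially. Every closed orbit is a straight line in a torus fibre, so it represents some non-zero $v\in\Lambda$. In particular it is not contractible. The conjugacy class of $v$ is its $\mathcal U$-orbit, and $\mathcal U$ acts freely on $\Lambda\setminus\{0\}$.

The orbits of period $T$ in the class of $v$ therefore correspond to the solutions $(s,\phi,\theta)\in\mathfrak h\times\T^n\times\S^1$ of
\[
P_lv_l=\frac T{n+1},\qquad l=0,\dots,n.
\]
Taking moduli determines $s$ and gives $T=(n+1)\prod|v_l|^{1/(n+1)}$. These periods form a discrete set, since $\prod|v_l|^2$ is an integer. Taking arguments gives $\theta+m\phi_l=-\arg v_l$. The homomorphism $(\phi,\theta)\mapsto(\theta+m\phi_l)_l$ is a covering of $\T^{n+1}$ of degree $(n+1)m^n$. So the orbits in the class of $v$ all have the same period, and they fill $(n+1)m^n$ fibres $\T^{2n+2}$. The velocity $(s,\phi,\theta)\mapsto\dot z$ is an immersion, so these families are Morse--Bott.

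By Theorem \ref{thm:cch}, the cylindrical contact homology of $Y_m$ in any primitive class has dimension
\[
0\qquad\text{or}\qquad2^{2n+1}(n+1)m^n.
\]
The second value occurs. Indeed, a primitive $v\in\Lambda$ is primitive in $\pi_1(Y_m)$, because $\pi_1(Y_m)/\Lambda$ is torsion-free. Hence the contact manifold $Y_m$ determines $m$. Allowing maps that reverse the co-orientation changes nothing, since $\theta\mapsto\theta+\pi$ is such a map.

The last assertion of the theorem follows from Gray stability. \qed

\begin{thebibliography}{99}

\bibitem{Ada} J. Adachi, \emph{Contact round surgery and symplectic round handlebodies}, Internat. J. Math. 25 (2014).

\bibitem{Ad} J. F. Adams, \emph{Vector fields on spheres}, Ann. of Math. 75 (1962).

\bibitem{Av} R. Avdek, \emph{Liouville hypersurfaces and connect sum cobordisms}, J. Symplectic Geom. 19 (2021).

\bibitem{BGZ} K. Barth, H. Geiges and K. Zehmisch, \emph{The diffeomorphism type of symplectic fillings}, J. Symplectic Geom. 17 (2019).

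\bibitem{Be} D. Bennequin, \emph{Entrelacements et \'equations de Pfaff}, Ast\'erisque 107--108 (1983).

\bibitem{Bi} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

\bibitem{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem{Bo} F. Bourgeois, \emph{A Morse--Bott approach to contact homology}, Ph.D. thesis, Stanford, 2002; Fields Inst. Commun. 35 (2003).

\bibitem{Ci} K. Cieliebak, \emph{Subcritical Stein manifolds are split}, arXiv:math/0204351.

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, AMS, 2012.

\bibitem{FPZ} E. Fern\'andez, \'A. del Pino and W. Zhou, \emph{The h-principle fails for prelegendrians in corank 2 fat distributions}, arXiv:2511.17780.

\bibitem{GNW} P. Ghiggini, K. Niederkr\"uger and C. Wendl, \emph{Subcritical contact surgeries and the topology of symplectic fillings}, J. \'Ec. polytech. Math. 3 (2016).

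\bibitem{Gi} E. Giroux, \emph{Une structure de contact, m\^eme tendue, est plus ou moins tordue}, Ann. Sci. \'Ec. Norm. Sup\'er. 27 (1994).

\bibitem{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Hi} P. J. Hilton, \emph{On the homotopy groups of the union of spheres}, J. London Math. Soc. 30 (1955).

\bibitem{HN} M. Hutchings and J. Nelson, \emph{$S^1$-equivariant contact homology for hypertight contact forms}, J. Topol. 15 (2022).

\bibitem{JZ} M. Jovanovic and I. Zelenko, \emph{H-principle for corank two distributions of odd rank and maximal first Kronecker index}, arXiv:2609.38214.

\bibitem{Kan} Y. Kanda, \emph{The classification of tight contact structures on the 3-torus}, Comm. Anal. Geom. 5 (1997).

\bibitem{Kap} A. Kaplan, \emph{Fundamental solutions for a class of hypoelliptic PDE generated by composition of quadratic forms}, Trans. Amer. Math. Soc. 258 (1980).

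\bibitem{KPU} H. Kasuya, D. Popovici and L. Ugarte, \emph{Higher-degree holomorphic contact structures}, arXiv:2502.01447.

\bibitem{MP} J. Mart\'inez-Aguinaga and \'A. del Pino, \emph{Convex integration with avoidance and hyperbolic (4,6) distributions}, arXiv:2112.14632.

\bibitem{MNW} P. Massot, K. Niederkr\"uger and C. Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. 192 (2013).

\bibitem{Mc87} D. McDuff, \emph{Applications of convex integration to symplectic and contact geometry}, Ann. Inst. Fourier 37 (1987).

\bibitem{Mc91} D. McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).

\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., AMS, 2012.

\bibitem{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

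\bibitem{Mo} R. Montgomery, \emph{A tour of subriemannian geometries, their geodesics and applications}, AMS, 2002.

\bibitem{Na} I. Nakamura, \emph{Complex parallelisable manifolds and their small deformations}, J. Differential Geom. 10 (1975).

\bibitem{We80} A. Weinstein, \emph{Fat bundles and symplectic manifolds}, Adv. Math. 37 (1980).

\bibitem{We91} A. Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. 20 (1991).

\end{thebibliography}

\end{document}
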